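\documentclass[10pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem*{theoremA}{Theorem A}

\def\R{{\mathbb R}}
\def\eps{\varepsilon}
\def\epi{\operatorname{epi}}
\def\cC{{\mathcal C}}

\begin{document}

\title{A central limit theorem for floating functions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the iterated floating functions of any integrable log concave function converge, after affine normalization, to a Gaussian. Likewise, iterated floating sets of unbounded convex sets approach paraboloids, and iterated floating bodies approach ellipsoids if the volume fractions that are cut off stay below a dimensional constant. The rates are explicit, no smoothness is assumed, and the parameter $\delta$ does not tend to $0$. This solves the homothety problem for floating functions in every dimension and for every $\delta$: only Gaussians are proportional to one of their floating functions.
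\end{abstract}

\section{Introduction}

The floating body $K_\delta$ of a convex body $K$ is what remains of $K$ when all caps of volume at most $\delta$ are removed \cite{BL,SW1}. Much of its theory concerns the limit $\delta\to0$, in which the construction becomes local and produces affine surface area. For fixed $\delta$ it is a nonlinear and nonlocal operation, and far less is known.

The basic question for fixed $\delta$ is the homothety problem of Sch\"utt and Werner \cite{SW2}: must a body that is homothetic to $K_\delta$ be an ellipsoid? They proved this when homothety holds along a sequence $\delta_j\to0$. Stancu \cite{St} and Werner and Ye \cite{WY} treated a single $\delta$ below a threshold that depends on $K$. The answer is positive for symmetric planar bodies and symmetric bodies of revolution \cite{Rev}. On the other hand, there are non-symmetric planar counterexamples for some volume fractions close to $1/2$ \cite{ANRSY}.

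Li, Sch\"utt and Werner \cite{LSW} extended the construction to unbounded convex sets. By applying it to the epigraph of $\psi$ they defined the floating function $f_\delta$ of a log concave function $f=e^{-\psi}$, and they computed the asymptotics of $\int(f-f_\delta)$ as $\delta\to0$. The analogues of ellipsoids are now the Gaussians, which satisfy $f_\delta=\lambda f$. This is Archimedes' theorem that segments of a paraboloid of equal height have equal volume.

Here we keep $\delta$ fixed and iterate. We find that Gaussians are the only self-similar functions and that they attract all others.

\vskip 2mm\noindent
{\bf Theorem 1.} {\em Let $f$ be log concave on $\R^n$ with $0<\int f<\infty$. Let $\delta>0$ and $0<\alpha<\frac{n+2}{4n+4}$. Put $f_0=f$ and $f_{m+1}=(f_m)_\delta$. Then there are affine bijections $A_m$ of $\R^n$ and a constant $c=c(f,\delta,\alpha)$ such that for all $m\ge1$ and $1\le p\le\infty$,
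$$
\Big\|\frac{f_m\circ A_m}{\max f_m}-e^{-|x|^2/2}\Big\|_{L^p(\R^n)}\le c\,m^{-\alpha}.
$$}

Theorems \ref{sets} and \ref{bodies} below are the corresponding results for unbounded convex sets and for convex bodies. Their constants do not depend on the initial set. They imply that ellipsoids and paraboloids are the only convex sets without lines from which the operation $C\mapsto C_\delta$ can be run backwards indefinitely. They also give a converse to Archimedes' theorem that uses a single volume. The converse of Kim and Kim \cite{KK} assumes smoothness and uses segments of all small heights.

The continuous model for these results is the affine normal flow. Andrews \cite{An1,An3} proved that it rounds convex bodies into ellipsoids. Loftin and Tsui \cite{LT} constructed it for unbounded sets and showed that its ancient solutions are ellipsoids and paraboloids. Moisan \cite{Mo} used iterated floating bodies to approximate it in the plane. We use the flow only to come close to a quadric. It cannot take us further, because a fixed $\delta$ leaves an error that does not tend to $0$.

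To remove this error we use an improvement of flatness, a scheme familiar from regularity theory and homogenization \cite{AL,Sa}. The compactness that the scheme requires usually comes from an elliptic estimate such as Harnack's inequality. We obtain it from convexity instead. The deviation from a quadric satisfies a linear sub-mean value inequality, and so does the deviation of the dual object. One inequality rests on the fact that a ball is centered at its centroid, and the other on Minkowski's first inequality. Together they force uniform convergence. Asymptotic mean value formulas related to the first of them appear in \cite{BCMR}.

\section{Floating sets and the affine normal flow}

Let $n\ge1$. We write $|\cdot|$ for volume and for the Euclidean norm, $B$ for the unit ball of $\R^{n+1}$, and $B_r$ for the ball of radius $r$ about $0$ in $\R^n$. The support and radial functions of a convex body $K$ are $h_K$ and $\rho_K$. The Banach--Mazur distance $d(K,L)$ is the least $\lambda$ such that $L'\subset K\subset x+\lambda L'$ for some $x$ and some affine image $L'$ of $L$. Constants $c,c'>0$ may change from line to line. They depend only on $n$ and on parameters that have been fixed.

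Let $\cC$ be the class of closed convex sets in $\R^{n+1}$ that have interior points and contain no line. A {\em cap} of $C\in\cC$ is a bounded intersection of $C$ with a closed halfspace that has positive volume. Following \cite{LSW}, the {\em floating set} of $C$ is
$$
C_\delta=\bigcap\{H^+:\ |C\cap H^-|\le\delta\},
$$
where $H^\pm$ are the closed halfspaces bounded by a hyperplane $H$. For affine bijections $A$,
\begin{equation}\label{basic}
(AC)_{|\det A|\delta}=A(C_\delta),\qquad\text{and}\qquad C\subset D\ \Rightarrow\ C_\delta\subset D_\delta .
\end{equation}
A set with interior points that contains a line equals its floating set. If $C\in\cC$ is unbounded, then $C_\delta\in\cC$, since $C$ contains ellipsoids of arbitrarily large volume. Every $H^+$ above is stable under the recession directions of $C$, so $C$ and $C_\delta$ have the same recession cone. For convex bodies, John's theorem gives $\delta_1=\delta_1(n)>0$ with
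\begin{equation}\label{half}
|K|/2\le|K_\delta|\le|K|-\delta\qquad\text{if }\ \delta\le\delta_1|K|.
\end{equation}

\subsection{Floating functions}

Our convex functions $\psi$ are lower semicontinuous and may take the value $+\infty$. They satisfy $0<\int e^{-\psi}<\infty$, so they grow at least linearly. As in \cite{LSW}, $\epi\psi_\delta=(\epi\psi)_\delta$ and $f_\delta=e^{-\psi_\delta}$. Equivalently,
\begin{equation}\label{sup}
\psi_\delta=\sup\Big\{\ell:\ \ell\text{ affine},\ \int(\ell-\psi)_+\le\delta\Big\}.
\end{equation}
The set of these $\ell$ is closed and convex. Hence the Legendre transform of $\psi_\delta$ is
\begin{equation}\label{leg}
(\psi_\delta)^*(p)=\inf\Big\{s:\ \int(\langle p,x\rangle-s-\psi(x))_+\,dx\le\delta\Big\}.
\end{equation}
We attach to $\delta$ the {\em time step}
$$
\tau(\delta)=c_{n+1}\,\delta^{\frac2{n+2}},\qquad c_{n+1}=\frac12\Big(\frac{n+2}{|B_1|}\Big)^{\frac2{n+2}}.
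$$
If $Q$ is quadratic with positive definite Hessian, then $Q_\delta=Q+\tau(\delta)(\det\nabla^2Q)^{1/(n+2)}$.

\subsection{The flow}

In the affine normal flow a convex hypersurface moves inwards with normal speed $\kappa^{1/(n+2)}$, where $\kappa$ is the Gauss curvature. For graphs this reads $\partial_t\Psi=(\det\nabla^2\Psi)^{1/(n+2)}$. The flow preserves inclusions and shrinks ellipsoids homothetically. We quote the following facts from \cite{An1,An3} (see also \cite{An2} for $n=1$) and \cite{LT}.

\begin{theoremA}
For $D\in\cC$ there is a continuous family $D(t)\in\cC$, $0\le t<T$, with $D(0)=D$, whose boundaries form for $t>0$ a smooth solution of the flow with positive curvature.

(i) If $D$ is bounded, then $T<\infty$ and $d(D(t),B)\to1$ as $t\to T$.

(ii) If $D$ is unbounded, then $T=\infty$, and $D(t)$ is the closure of the union of the sets $K(t)$ over all convex bodies $K$ in the interior of $D$.
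\end{theoremA}

\section{Main theorems and consequences}
\setcounter{theorem}{1}

Let $\Sigma=\{(x,y)\in\R^n\times\R:\ |x|^2/2\le y\le1\}$ be the standard segment of a paraboloid.

\begin{theorem}\label{sets}
Let $0<\alpha<\frac12$. There is $c=c(n,\alpha)$ with the following property. Let $C_0\in\cC$ be unbounded, let $\delta>0$, and put $C_{m+1}=(C_m)_\delta$. Then for $m\ge1$ every cap $\Gamma$ of $C_m$ satisfies
$$
d(\Gamma,\Sigma)\le1+c\Big(\frac{1+(|\Gamma|/\delta)^{2/(n+2)}}{m}\Big)^{\alpha}.
$$
\end{theorem}

\begin{theorem}\label{bodies}
Let $0<\alpha<\frac{n+4}{(n+1)(n+2)}$. There are $\delta_*>0$ and $c$, depending only on $n$ and $\alpha$, with the following property. Let $K_0\subset\R^{n+1}$ be a convex body, and let each $K_{m+1}$ be a floating body of $K_m$ with a parameter in $(0,\delta_*|K_m|]$. Then
$$
d(K_m,B)\le1+c\big(|K_m|/|K_0|\big)^{\alpha}.
$$
\end{theorem}

If the same volume fraction is cut off at each step, the convergence in Theorem \ref{bodies} is exponential in $m$. By the examples in \cite{ANRSY}, some bound on the fraction is necessary. The theorems are proved in Section 4. We first draw consequences, and for this we fix one $\alpha$ and a corresponding $\delta_*\le\delta_1$.

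\begin{corollary}\label{ancient}
Let $C\in\cC$ and $\delta>0$. Then $C$ is a solid ellipsoid or a solid elliptic paraboloid if and only if, for every $m$, it arises from some closed convex set by $m$ applications of $D\mapsto D_\delta$.
\end{corollary}

\begin{proof}
An ellipsoid is the floating body of a dilate, and a paraboloid is the floating set of a translate. For the converse write $C=C_m$, where $C_0\in\cC$ depends on $m$.

If $C$ is unbounded, Theorem \ref{sets} with $m\to\infty$ shows that all caps of $C$ are affine images of $\Sigma$. Exhaust $C$ by parallel caps. Their curved parts overlap, so they lie on one paraboloid.

If $C$ is bounded, fix an integer $k\ge1/\delta_*$. Each step removes volume at least $\delta$, so $|C_{m-k}|\ge\delta/\delta_*$ and $|C_0|\ge m\delta$. By (\ref{half}), $|C_{m-k}|$ is bounded independently of $m$. Theorem \ref{bodies} gives $d(C_{m-k},B)\to1$. Thus, after volume preserving affine maps, a subsequence of the bodies $C_{m-k}$ tends to a ball. Enclose them between concentric balls and apply $k$ further steps. The radius of $(rB)_\delta$ is continuous in $r$, so $d(C,B)=1$.
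\end{proof}

\begin{corollary}\label{homothety}
Let $\delta>0$.

(i) A log concave $f$ with $0<\int f<\infty$ satisfies $f_\delta=\lambda f$ for some $\lambda$ if and only if it is a multiple of a Gaussian density.

(ii) An unbounded $C\in\cC$ is mapped onto $C_\delta$ by a volume preserving affine map if and only if it is a solid elliptic paraboloid.

(iii) If $\delta\le\delta_*|K|$, a convex body $K$ is affinely equivalent to $K_\delta$ if and only if it is an ellipsoid.
\end{corollary}

\begin{proof}
The ``if'' parts were noted above. If $C_\delta=AC$ with $|\det A|=1$, then $C$ is the $m$-th iterate of $A^{-m}C$, and Corollary \ref{ancient} gives (ii). Part (i) is the case of a vertical translation. If $K_\delta=AK$, then by (\ref{basic}) Theorem \ref{bodies} applies to $K_m=A^mK$. This gives (iii).
\end{proof}

In (ii) the map must preserve volume. Indeed, the set $\{x\in\R_+^{n+1}:x_1\cdots x_{n+1}\ge1\}$ is invariant under positive diagonal maps of determinant $1$, so all its floating sets are dilates of it.

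\section{Proofs of the theorems}

\subsection{Mean value inequalities}

On $X=\R^n$ or $X=S^n$, let $M_\theta g(x)$ be the mean of $g$ over the geodesic ball of radius $\theta$ about $x$. The operator $M_\theta$ is symmetric, and for smooth $g$
\begin{equation}\label{taylor}
M_\theta g=g+\frac{\theta^2}{2}\,\frac{\Delta g}{n+2}+O(\theta^4).
\end{equation}
We use Minkowski's first inequality \cite{Sch} in the following form, where $S_{\Gamma_0}$ is the surface area measure of $\Gamma_0$: for convex bodies $\Gamma,\Gamma_0$,
\begin{equation}\label{mink}
|\Gamma|\ge|\Gamma_0|\quad\Rightarrow\quad\int(h_\Gamma-h_{\Gamma_0})\,dS_{\Gamma_0}\ge0 .
\end{equation}

\begin{lemma}\label{meanflat}
Let $Q(x)=|x|^2/2$ and $\tau=\tau(\delta)=\theta^2/2$. Then
$$
\psi_\delta-Q-\tau\le M_\theta(\psi-Q),\qquad(\psi_\delta)^*-Q+\tau\le M_\theta(\psi^*-Q).
$$
\end{lemma}

\begin{proof}
We may assume that the right hand sides are finite at the points considered. Note that $\delta=|B_\theta|\theta^2/(n+2)$ and $M_\theta Q=Q+\tau-\theta^2/(n+2)$. For $\ell$ as in (\ref{sup}),
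$$
\ell(x)-M_\theta\psi(x)=M_\theta(\ell-\psi)(x)\le\delta/|B_\theta|=\theta^2/(n+2).
$$
This is the first inequality.

Let $s<(\psi_\delta)^*(p)$. The set $\Gamma=\{\psi(x)\le y\le\langle p,x\rangle-s\}$ is bounded, as $\psi^*$ is finite near $p$, and $|\Gamma|>\delta$. Put $s_0=Q(p)-\tau$ and $\Gamma_0=\{Q(x)\le y\le\langle p,x\rangle-s_0\}$, so that $|\Gamma_0|=\delta$. The curved part of $\partial\Gamma_0$ has vector area element $(x,-1)\,dx$, $|x-p|\le\theta$, and $(h_\Gamma-h_{\Gamma_0})(x,-1)\le\psi^*(x)-Q(x)$. The flat part has vector area $|B_\theta|(-p,1)$, and $(h_\Gamma-h_{\Gamma_0})(-p,1)\le s_0-s$. So (\ref{mink}) gives $s-s_0\le M_\theta(\psi^*-Q)(p)$.
\end{proof}

For a body $K$ with $0$ in its interior, let $\omega(K)$ be the maximum of $|u-\xi|^2$ over all $u\in S^n$ and all outer unit normals $\xi$ at $\rho_K(u)u$. For such a pair,
\begin{equation}\label{angle}
\tfrac12\rho_K(u)|u-\xi|^2=\rho_K(u)-h_K(\xi)\le h_K(u)-h_K(\xi).
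\end{equation}

\begin{lemma}\label{meanround}
Let $\delta$ be the volume of a cap of $B$ of small angular radius $\theta$, and let $K$ be close to $B$. There are numbers $\Lambda,\Lambda'=1+\frac{n+1}{n+2}\theta^2+O(\theta^4)$, independent of $K$, such that
\begin{align*}
\frac{h_{K_\delta}}{\cos\theta}-1&\le\Lambda\,M_\theta(h_K-1),\\
1-\Big(\frac{\rho_{K_\delta}}{\cos\theta}\Big)^{n+1}&\le\Lambda'M_\theta(1-\rho_K^{n+1})+c\,\theta^2\omega(K_\delta).
\end{align*}
\end{lemma}

\begin{proof}
Fix $u\in S^n$ and let $U$ be the geodesic ball of radius $\theta$ about $u$. For $s<h_{K_\delta}(u)$, apply (\ref{mink}) to $\Gamma=K\cap\{\langle x,u\rangle\ge s\}$ and $\Gamma_0=B\cap\{\langle x,u\rangle\ge\cos\theta\}$. We get
$$
|B_1|\sin^n\theta\,(s-\cos\theta)\le\int_U(h_K-1).
$$
This is the first inequality, with $\Lambda=|U|/(|B_1|\sin^n\theta\cos\theta)$.

Let $r=\rho_{K_\delta}(u)$. By compactness, $ru$ lies on a support hyperplane of $K_\delta$ that cuts off volume exactly $\delta$ from $K$. Its normal is parallel to $u+e$, where $e\perp u$ and $|e|^2\le c\,\omega(K_\delta)$. Put $R(v)=r/\langle v,u+e\rangle$ and $R_0(v)=\cos\theta/\langle v,u\rangle$. In polar coordinates,
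$$
\int_U(\rho_K^{n+1}-R^{n+1})\le(n+1)\delta=\int_U(1-R_0^{n+1}).
$$
The mean of $R_0^{n+1}$ over $U$ is $1-\frac{n+1}{n+2}\theta^2+O(\theta^4)$. Call it $1/\Lambda'$. When we expand $R^{n+1}$ in $e$, the linear term has mean $0$ by symmetry. Since $|\langle v,e\rangle|\le\theta|e|$ on $U$, the mean of $R^{n+1}$ is at most $(r/\cos\theta)^{n+1}/\Lambda'+c\theta^2|e|^2$. The second inequality follows.
\end{proof}

\subsection{Compactness}

Let $P_t=\exp(t\Delta/(n+2))$ be the heat semigroup on $X$.

\begin{lemma}\label{kernel}
For each $j$ let $\Pi_j$ be a finite product of operators $M_\theta$. Suppose that the largest radius tends to $0$ and that $\sum\theta^2/2\to t>0$. If $g_j$ are uniformly bounded, supported in a fixed compact set and weakly convergent to $g$, then $\Pi_jg_j\to P_tg$ uniformly.
\end{lemma}

\begin{proof}
Since $P_tg_j\to P_tg$ uniformly, it suffices to show that the kernel of $\Pi_j$ tends to that of $P_t$ in $L^2$. By (\ref{taylor}), the Fourier multipliers converge pointwise. Let $\mu_k(\theta)$ be the multiplier of $M_\theta$ at frequencies of length $k$, respectively on spherical harmonics of degree $k$. We claim that for large $k$ and all $\theta\le1$,
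\begin{equation}\label{mult}
|\mu_k(\theta)|\le(1+c'k^2\theta^2)^{-1/2}.
\end{equation}
Granting this, fix a small $\theta_0$. By concavity of the logarithm, for large $j$ and $k$ the multiplier of $\Pi_j$ is at most $(1+c'k^2\theta_0^2)^{-t/(2\theta_0^2)}$ in modulus. This decays like an arbitrarily high power of $k$, and dominated convergence finishes the proof.

For (\ref{mult}) it is enough to have $|\mu_k|\le c/(k\theta)$ and $|\mu_k|\le1-c'\min(1,k^2\theta^2)$. On $\R^n$ these are standard bounds for the Fourier transform of a ball. On $S^n$, the Funk--Hecke formula gives
$$
\mu_k(\theta)=\frac{|B_1|\sin^n\theta}{|U|}\cdot\frac{C^\lambda_{k-1}(\cos\theta)}{C^\lambda_{k-1}(1)},\qquad\lambda=\frac{n+1}2\ge1,
$$
where $U$ is a geodesic ball of radius $\theta$. The first factor is at most $1$. The second, a normalized Gegenbauer polynomial, equals $\sum_{i=0}^{k-1}p_i\cos((k-1-2i)\theta)$, where the probability vector $p$ is proportional to $\frac{(\lambda)_i}{i!}\frac{(\lambda)_{k-1-i}}{(k-1-i)!}$ \cite[\S4.9]{Sz}. This vector is symmetric and log concave, and $\max p_i\le c/k$. So it is a mixture of uniform distributions on centered blocks of lengths $L$, and the second factor equals
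$$
\sum_Lw_L\frac{\sin L\theta}{L\sin\theta},\qquad w_L\ge0,\quad\sum w_L=1,\quad\sum\frac{w_L}L=\max p_i\le\frac ck .
$$
The first bound follows at once. The second follows because at least half of the weight lies on $L\ge k/(2c)\ge2$.
\end{proof}

The next lemma takes the place of a Harnack inequality. For each $j$ we are given a grid of times covering $[T_0,T_1]$. Its steps $\tau=\theta^2/2$ may vary, and the largest one tends to $0$. Functions on the grid are extended to be constant between grid times.

\begin{lemma}\label{compact}
Let $\Omega\subset X$ be open and $\eps_j\to0$. Let $a_j(x,t)$ and $a_j^*(x,t)$ be functions on $X\times[T_0,T_1]$ that are bounded by $c$ in modulus. Assume the following, uniformly on $\Omega\times[T_0,T_1]$.

(a) At grid times $a_j(t+\tau)\le M_\theta a_j(t)+c\tau$, and the same holds for $a_j^*$.

(b) $a_j+a_j^*\ge-o(1)$.

(c) $a_j(\cdot,t)$ is $c/\sqrt{\eps_j}$-Lipschitz, and for each $(x,t)$ there is $y$ within distance $c\sqrt{\eps_j}$ of $x$ such that $a_j^*(x,t)+a_j(y,t)\le o(1)$.

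\noindent
Then along a subsequence $a_j\to a$ and $a_j^*\to-a$ locally uniformly on $\Omega\times(T_0,T_1]$, with $a$ continuous. If moreover $a_j(t+\tau)\le(1+\nu\tau)M_\theta a_j(t)+o(\tau)$ locally uniformly, and likewise for $a_j^*$, then
\begin{equation}\label{heat}
\partial_ta=\frac{\Delta a}{n+2}+\nu a .
\end{equation}
\end{lemma}

\begin{proof}
We first localize. Let $\Omega'$ be open and relatively compact in $\Omega$. Take a smooth $\phi\ge0$ that vanishes on $\Omega'$ and equals $2c$ outside a compact subset of $\Omega$. Replace $a_j$ by $\max(a_j-\phi,-c)$, and do the same with $a_j^*$. The functions are unchanged on $\Omega'$ and constant outside a compact set. By (\ref{taylor}) they satisfy (a) on all of $X$, with a new constant.

Pass to a subsequence for which weak limits $a(s),a^*(s)$ exist for all $s$ in a countable dense set $J\subset(T_0,T_1)$. Iterating (a) and using Lemma \ref{kernel}, we get for $s\in J$ and $t_j\to t>s$, uniformly in space,
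\begin{equation}\label{upper}
a_j(t_j)\le P_{t-s}a(s)+c(t-s)+o(1),
\end{equation}
and likewise for $a_j^*$. Hence, for every test function $\chi\ge0$ and a suitable $c$, the bounded functions $\int\chi a(t)-ct$ and $\int\chi a^*(t)-ct$ are nonincreasing on $J$.

We claim that $a(t')+a^*(t')=0$ on $\Omega'$ for $t'\in J$. Take test functions $\chi_0,\chi\ge0$ in $\Omega'$ with $\chi=1$ near the support of $\chi_0$, and let $0<\eta<1$. By monotonicity there are $s<t<t'$ in $J$ with $t'-s\le\eta$ and $\int\chi(a(s)-a(t))\le\eta$. Put
$$
F=P_{t-s}a(s)+c(t-s),\qquad G_j=(F-a_j(t))_+ .
$$
By (\ref{upper}), $\int\chi G_j\le c\eta+o(1)$. As $F$ is smooth, $G_j$ is $c/\sqrt{\eps_j}$-Lipschitz for large $j$. It is also bounded. For $x$ in the support of $\chi_0$ and $y$ as in (c) we therefore have
$$
a_j^*(x,t)+F(x)\le G_j(y)+o(1),\qquad G_j(y)^{n+1}\le c\,M_{c\sqrt{\eps_j}}\,G_j(x).
$$
The last inequality holds because $G_j\ge G_j(y)/2$ on a ball of radius $c'\sqrt{\eps_j}\,G_j(y)$ about $y$. Integrate in $x$, and use H\"older's inequality and $a(t)\le F$. This gives $\int\chi_0(a+a^*)(t)\le c\eta^{1/(n+1)}$. By monotonicity a bound of the same form holds at $t'$. Letting $\eta\to0$ and using (b) proves the claim.

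It follows that $P_{t-s}(a+a^*)(s)\le c(t-s)$ on any compact subset of $\Omega'$. On such a set, (b) and the two inequalities (\ref{upper}) show that both $a_j(t_j)$ and $-a_j^*(t_j)$ are within $c(t-s)+o(1)$ of $P_{t-s}a(s)$. The latter function is continuous in $(x,t)$ for $t>s$, and $s$ may be taken arbitrarily close to $t$. This proves locally uniform convergence to a continuous limit.

Finally, multiply the additional inequalities by a nonnegative test function and sum over the grid. By (\ref{taylor}) and the symmetry of $M_\theta$, both $a$ and $-a$ are distributional subsolutions of (\ref{heat}).
\end{proof}

\subsection{Convergence to the flow}

The {\em elapsed time} of a sequence of floating operations is the sum of their time steps $\tau(\delta)$.

\begin{lemma}\label{flowbody}
Let convex bodies $K^j$ converge to a convex body $K$. Apply to $K^j$ floating operations whose largest parameter tends to $0$, and whose elapsed time tends to a number $t$ less than the lifetime of $K(\cdot)$. Then the resulting bodies converge to $K(t)$.
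\end{lemma}

\begin{proof}
Let $L(s)$ be a smooth compact solution with positive curvature on a compact time interval. Comparison with osculating ellipsoids shows that a cap of $L(s)$ of volume $\delta$ has height $\tau\kappa^{1/(n+2)}(1+o(1))$, where $\tau=\tau(\delta)$, uniformly in $s$ and in the direction. So for $\eta>0$ and small $\delta$,
$$
L(s+(1+\eta)\tau)\subset L(s)_\delta\subset L(s+(1-\eta)\tau).
$$
By (\ref{basic}) these inclusions can be iterated. Put $0$ in the interior of $K$. For small $s>0$ and large $j$ we have $(1-\eta)K(s)\subset K^j\subset(1+\eta)K(s)$. Apply the inclusions to the solutions starting from these two smooth bodies, which are rescalings of $K(s+\cdot)$. Then let $s,\eta\to0$.
\end{proof}

\begin{lemma}\label{flowset}
Let $C^j$ and $D$ be epigraphs in $\cC$ that lie in $\{y\ge0\}$ and contain $B_r\times[1,\infty)$. Suppose that the sets $C^j\cap\{y\le N\}$ are bounded and converge to $D\cap\{y\le N\}$ for all $N>1$. Let $\delta_j\to0$ and $m_j\tau(\delta_j)\to t>0$. Then the $m_j$-th iterate of $C^j$ with parameter $\delta_j$ converges locally to $D(t)$.
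\end{lemma}

\begin{proof}
By Lemma \ref{flowbody} and Theorem A(ii), every subsequential limit $D'$ contains $D(t)$. For the opposite inclusion we must show that the far part of $C^j$ has no influence.

Fix $0<\mu<1$ and put $S(x,y)=((1-\mu)x,y+2\mu)$. For $z=(x,y)\in D$ we have $Sz=(1-\mu)z+\mu(0,y+2)$. Hence the ellipsoid $E(z)$ with center $Sz$, horizontal semiaxes $\mu r/2$ and vertical semiaxis $\mu(y+1)/2$ lies in the interior of $D$. Its volume tends to infinity with $y$. Let $N$ be so large that $E(z)$ keeps at least half its linear size under the flow up to time $t+1$ whenever $Sz$ has height at least $N-2$. Choose a strictly convex body $L$ in the interior of $D$ that contains all $E(z)$ for which $Sz$ has height at most $N$.

Let $G_m$ and $L_m$, $m\le m_j$, be the iterates of $SC^j$ and $L$ with parameter $\delta'=(1-\mu)^n\delta_j$. By Lemma \ref{flowbody}, the $L_m$ are uniformly close to a compact family of strictly convex bodies $L(s)$. So for large $j$:
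\begin{itemize}
\item $G_0\cap\{y\le N\}\subset L_0$, and $G_0\cap\{N-1\le y\le N\}\subset L_m$ for all $m$;
\item if $W$ is a halfspace with $|L_m\cap W|\le\delta'$, then $L_m\cap W$ has diameter less than $1$.
\end{itemize}
We show by induction that $G_m\cap\{y\le N\}\subset L_m$. Suppose that this holds for $m$, and that $z\in G_{m+1}\setminus L_{m+1}$ has height at most $N$. Then its height is less than $N-1$. There is a halfspace $W$ with $z$ in its interior and $|L_m\cap W|\le\delta'$. If $G_m\cap W$ reached height $N$, a segment starting at $z$ of length greater than $1$ would lie in $L_m\cap W$. Hence $G_m\cap W\subset L_m\cap W$. But then $z\notin G_{m+1}$, a contradiction.

Letting $j\to\infty$ and then $N\to\infty$, we get $SD'\subset D\big((1-\mu)^{2n/(n+2)}t\big)$. Now let $\mu\to0$.
\end{proof}

\subsection{Proof of Theorem \ref{bodies}}

Take $\delta_*\le\delta_1$. By changing the sequence after the index of interest, we may assume that $|K_m|\to0$.

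\begin{lemma}\label{impround}
There are $v\in(0,1)$ and $\eps_0,\delta_*,c>0$ with the following property. Suppose that $d(K_0,B)\le1+\eps$ with $0<\eps\le\eps_0$, and let $M$ be the first index with $|K_M|\le v|K_0|$. Then $d(K_m,B)\le1+c\eps$ for $m\le M$, and $d(K_M,B)\le1+(v/2)^\alpha\eps$.
\end{lemma}

\begin{proof}
Put $v=e^{-(n+1)T}$, with $T\ge1$ to be chosen. We may assume that $B\subset K_0\subset(1+2\eps)B$. Applying the same floating parameters to $B$ produces balls $r_mB$. Write $r_{m+1}=r_m\cos\theta_m$ and $t_m=\sum_{i<m}\theta_i^2/2$.

Let $\eta_m$ be the Hausdorff distance from $K_m/r_m$ to $B$. Lemma \ref{meanround}, applied to the balls $(1\pm\eta_m)B$, for which $\omega=0$, gives $\eta_{m+1}\le(1+c\theta_m^2)\eta_m$. Thus $\eta_m\le2\eps e^{ct_m}$ for $t_m\le T+2$, provided $\eps_0$ and $\delta_*$ are small. Also $t_M\to T$ as $\eps,\delta_*\to0$. The first assertion follows.

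Suppose that the second fails along a sequence with $\eps,\delta_*\to0$. We omit the index $j$ and put
$$
a(t_m)=\frac{h_{K_m}/r_m-1}{\eps},\qquad a^*(t_m)=\frac{1-(\rho_{K_m}/r_m)^{n+1}}{(n+1)\eps}=\frac{1-\rho_{K_m}/r_m}{\eps}+O(\eps).
$$
We check the hypotheses of Lemma \ref{compact} on $S^n\times[0,T+1]$. By (\ref{angle}), $\omega(K_m)\le c\eps$, so Lemma \ref{meanround} gives (a). Condition (b) follows from $\rho\le h$. For (c), use $h^2+|\nabla h|^2\le\max\rho^2$, where $\nabla$ is the spherical gradient, and $h(\xi)\le\rho(u)$ for the pairs in (\ref{angle}).

So a subsequence converges locally uniformly for $t>0$ to a continuous function $\bar a$. Now (\ref{angle}) improves to $\omega(K_m)=o(\eps)$, locally uniformly for $t>0$. Lemmas \ref{meanround} and \ref{compact} then give
$$
(n+2)\,\partial_t\bar a=\Delta\bar a+2(n+1)\bar a,\qquad|\bar a|\le2e^{ct}.
$$
On harmonics of degree at least $3$ we have $-\Delta\ge3(n+2)$. Hence $\bar a(T)$ differs from a polynomial $g$ of degree at most $2$ by at most $c(n)e^{-(n+4)T/(n+2)}$. Up to $O(\eps^2)$, the function $1+\eps g$ is the support function of an ellipsoid. Therefore
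$$
d(K_M,B)\le1+\Big(c(n)\,v^{\frac{n+4}{(n+1)(n+2)}}+o(1)\Big)\eps .
$$
This is a contradiction if $T$ was chosen large in terms of $n$ and $\alpha$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{bodies}]
After decreasing $\delta_*$, there is $v_0>0$ such that every sequence as in the theorem has an index $m_0$ with $|K_{m_0}|\ge v_0|K_0|$ and $d(K_{m_0},B)\le1+\eps_0$. Otherwise take counterexamples with $\delta_*,v_0\to0$ and put the initial bodies in John position. A subsequence converges to a body $K$. By Theorem A(i) there is $t$ with $d(K(t),B)<1+\eps_0$, and Lemma \ref{flowbody} gives a contradiction.

Let $m_{i+1}$ be the first index with $|K_{m_{i+1}}|\le v|K_{m_i}|$. For $m_i\le m\le m_{i+1}$, Lemma \ref{impround} gives $d(K_m,B)\le1+c(v/2)^{\alpha i}$, while (\ref{half}) gives $|K_m|\ge v_0(v/2)^{i+1}|K_0|$. For $m\le m_0$ we use $d(K_m,B)\le n+1$.
\end{proof}

\subsection{Proof of Theorems 1 and \ref{sets}}

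An {\em orbit} with step $\tau=\tau(\delta)$ is a finite family of convex functions $\varphi_t$, $t=0,-\tau,-2\tau,\dots$, with $\varphi_{t+\tau}=(\varphi_t)_\delta$. A {\em rescaling} of it is
$$
\tilde\varphi_t(x)=\frac{\varphi_{\lambda^2t}(x_0+Ax)-y_0}{b},\qquad A\in GL(n),\quad b>0,\quad\lambda^{n+2}=b\,|\det A| .
$$
By (\ref{basic}) this is an orbit with step $\tau/\lambda^2$. We call $\lambda$ the {\em ratio} and $b$ the {\em height factor}. If $H$ is positive definite, then for any $\lambda>0$ the choice
\begin{equation}\label{normal}
b=\lambda^2(\det H)^{1/(n+2)},\qquad A=b^{1/2}H^{-1/2}
\end{equation}
has ratio $\lambda$. It turns $y_0+\frac12\langle H(x-x_0),x-x_0\rangle+t(\det H)^{1/(n+2)}$ into $|x|^2/2+t$.

We put
$$
w_t(x)=\varphi_t(x)-|x|^2/2-t,\qquad w_t^*(p)=(\varphi_t)^*(p)-|p|^2/2+t .
$$
The orbit is {\em $\eps$-flat} if it is defined at all grid times in $[-1,0]$ and $|w_t|\le\eps$ on $B_4$ at these times. For small $\eps$, convexity then gives on $B_3$
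\begin{equation}\label{link}
|\nabla w_t|\le c\sqrt\eps\ \text{ a.e.},\qquad w_t^*(p)=\max_{|x-p|\le2\sqrt\eps}\Big(-\tfrac12|x-p|^2-w_t(x)\Big),\qquad|w_t^*|\le\eps .
\end{equation}

Let $\psi_0,\dots,\psi_m$ be the iterates of $\psi=\psi_0$ with parameter $\delta$. We regard them as an orbit with $\psi_m$ at time $0$. Define $Y>0$ by
$$
\int(\min\psi+Y-\psi)_+=\delta\,m^{(n+2)/2}.
$$

\begin{lemma}\label{start}
For each $\eps>0$ there is $c=c(n,\eps)$ such that, if $m\ge c$, this orbit has an $\eps$-flat rescaling with step in $[1/(cm),c/m]$ and height factor in $[Y/c,cY]$.
\end{lemma}

\begin{proof}
Suppose that there are counterexamples for $c=j\to\infty$. Rescale with height factor $Y$ so that $\min\psi=0$, $\int(1-\psi)_+=1$, and the John ellipsoid of $\{\psi\le1\}$ is a ball about $0$. Then $B_r\subset\{\psi\le1\}\subset B_R$ with $r,R$ depending only on $n$. The new parameter is $m^{-(n+2)/2}$, so the step is $c_{n+1}/m$ and the elapsed time is $t_0=c_{n+1}$.

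By Blaschke's selection theorem, a subsequence of the epigraphs converges to some $D$ as in Lemma \ref{flowset}. Write $D(t)=\epi\Psi_t$, and let $x_0$ minimize $\Psi_{t_0}$. Near $(x_0,t_0)$ the function $\Psi$ is smooth, and by Lemma \ref{flowset} the iterates converge to it uniformly. Apply (\ref{normal}) with $H=\nabla^2\Psi_{t_0}(x_0)$. By Taylor's formula the result is $(O(\lambda)+o(1))$-flat. A small fixed $\lambda$ gives a contradiction.
\end{proof}

\begin{lemma}\label{impflat}
Let $0<\beta<1$. There are $\gamma\in(0,\frac12)$ and $\eps_0,\tau_0,c>0$ with the following property. Every $\eps$-flat orbit with $0<\eps\le\eps_0$ and step at most $\tau_0$ has a $\gamma^\beta\eps$-flat rescaling with ratio $\gamma$ and $|b/\gamma^2-1|\le c\eps$.
\end{lemma}

\begin{proof}
Consider a sequence of $\eps$-flat orbits with $\eps,\tau\to0$. Put $a=w/\eps$ and $a^*=w^*/\eps$ on $B_3$, and extend them by $0$. By Lemma \ref{meanflat} and (\ref{link}), Lemma \ref{compact} applies with $\nu=0$ on the interior of $B_2$, for $-\frac12\le t\le0$. The limit $\bar a$ solves the heat equation (\ref{heat}) and $|\bar a|\le1$. By interior estimates, near $(0,0)$
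$$
\bar a=a_0+\langle l,x\rangle+\tfrac12\langle Sx,x\rangle+\frac{\operatorname{tr}S}{n+2}\,t+O\big(|x|^3+|t|^{3/2}\big),
$$
where the coefficients and the implied constant are bounded in terms of $n$. Put $H=I+\eps S$. Then $(\det H)^{1/(n+2)}=1+\eps\operatorname{tr}S/(n+2)+O(\eps^2)$. So for $|x|\le5\gamma$ and $-\gamma^2\le t\le0$, the function $\varphi_t$ is within $(c(n)\gamma^3+o(1))\eps$ of
$$
\eps a_0+\eps\langle l,x\rangle+\tfrac12\langle Hx,x\rangle+t(\det H)^{1/(n+2)} .
$$
This quadratic has its minimum at a point $x_0=O(\eps)$. The rescaling (\ref{normal}) with $\lambda=\gamma$ is therefore $(c(n)\gamma+o(1))\eps$-flat. If $\gamma$ is fixed so that $c(n)\gamma<\gamma^\beta$, no sequence of counterexamples can exist.
\end{proof}

We may assume that $\tau_0\le\gamma^2/8$. The next lemma handles the scales below a single step.

\begin{lemma}\label{small}
Let an orbit be $\eps$-flat with step $\tau\in[\tau_0,\frac18]$, where $\eps$ is small. Then $\varphi_0$ has a minimum point $x_0$ with
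$$
\varphi_0(x)-\varphi_0(x_0)=(1+O(\eps))\,|x-x_0|^2/2\qquad\text{for }|x-x_0|\le\tfrac14 .
$$
\end{lemma}

\begin{proof}
Let $t\in\{0,-\tau\}$ and $|p|<3$. Implicit differentiation in (\ref{leg}) shows that $\nabla(\varphi_t)^*(p)$ is the centroid of the section $\{x:\varphi_{t-\tau}(x)<\langle p,x\rangle-(\varphi_t)^*(p)\}$. This is Dupin's theorem. Thus $\nabla w_t^*(p)$ is the centroid of
$$
Z_p=\{g_p<0\},\qquad g_p(x)=|x|^2/2-\tau+w_{t-\tau}(x+p)+w_t^*(p).
$$
The function $g_p$ is convex, and $Z_p$ lies between the balls of radii $\sqrt{2\tau}\pm c\eps$ about $0$. Hence $|\nabla w_t^*|\le c\eps$ for $|p|<3$.

Take $t=-\tau$ first. Every subgradient $p$ of $\varphi_{-\tau}$ at a point $x\in B_2$ satisfies $|p|<3$, and hence $|p-x|\le c\eps$. So $w_{-\tau}$ is $c\eps$-Lipschitz on $B_2$.

Now take $t=0$ and $|p|\le1$. We get $|g_p-g_0|\le c\eps|p|$ on $B_1$. Since $g_0$ is convex and $g_0(0)\le-\tau/2$,
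$$
(1-c\eps|p|)Z_0\subset Z_p\subset(1+c\eps|p|)Z_0 .
$$
So the centroids of $Z_p$ and $Z_0$ differ by $O(\eps|p|)$. With $x_0$ the centroid of $Z_0$, integration gives
$$
(\varphi_0)^*(p)=(\varphi_0)^*(0)+\langle x_0,p\rangle+(1+O(\eps))|p|^2/2\qquad\text{on }B_1 .
$$
Taking the Legendre transform proves the lemma.
\end{proof}

\begin{proposition}\label{final}
Let $0<\beta<1$. There is $c=c(n,\beta)$ such that for $m\ge c$ and $0<s\le Y/c$ there is an affine bijection $A$ of $\R^n$ with
$$
\Big|\frac{\psi_m(Ax)-\min\psi_m}{s}-\frac{|x|^2}2\Big|\le c\Big(\frac sY+\frac1m\Big)^{\beta/2}\qquad\text{for }|x|\le2 .
$$
Moreover, $V(s)=\int(\min\psi_m+s-\psi_m)_+$ satisfies $s/Y\le c\,(V(s)/\delta)^{2/(n+2)}/m$.
\end{proposition}

\begin{proof}
We write $\approx$ for equality up to factors that depend only on $n$ and $\beta$. Take $\eps_0$ small in terms of $\gamma$ and $\tau_0$. Start from the $\eps_0$-flat rescaling of Lemma \ref{start}, and apply Lemma \ref{impflat} repeatedly. After $k$ applications the orbit is $\eps_k$-flat with $\eps_k=\gamma^{\beta k}\eps_0$. Since $\sum\eps_k$ is small, its step $\tau^{(k)}$ and its total height factor $b_k$ satisfy
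$$
\tau^{(k)}\approx\gamma^{-2k}/m,\qquad b_k\approx\gamma^{2k}Y .
$$
We stop at the first index $k_*$ with $\tau^{(k_*)}>\tau_0$. Then $\tau^{(k_*)}\le\frac18$ and $\gamma^{2k_*}\approx1/m$.

For $s\le b_0$, let $k\le k_*$ be maximal with $b_k\ge s$, and put $\sigma=s/b_k\le1$. Then $\eps_k\le c(s/Y+1/m)^{\beta/2}$. In the coordinates of the $k$-th rescaling, dilate the variable by $\sqrt\sigma$. If $k<k_*$ or $\sigma\ge\frac1{64}$, then $\sigma\approx1$, and flatness gives the first assertion with error $2\eps_k/\sigma$. Otherwise Lemma \ref{small}, after centering at $x_0$, gives it with error $c\eps_k$.

In both cases the cap has volume $\approx\sigma^{(n+2)/2}$ in the $k$-th coordinates. The quotient $V(s)/\delta$ is invariant under rescaling. Hence $(V(s)/\delta)^{2/(n+2)}\approx\sigma/\tau^{(k)}\approx ms/Y$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sets}]
Choose coordinates in which the hyperplane that cuts off $\Gamma$ is horizontal and some recession direction of $C_0$ points upwards. The sets $C_0$ and $C_m$ have the same recession cone and $\Gamma$ is bounded. Hence $C_0=\epi\psi$ with $0<\int e^{-\psi}<\infty$, and $|\Gamma|=V(s)$ for some $s$.

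The Banach--Mazur distance is bounded in terms of $n$. So we may assume that the quantity $(1+(|\Gamma|/\delta)^{2/(n+2)})/m$ is small. Apply Proposition \ref{final} with $\beta=2\alpha$. Its second assertion at the level $Y/c$, together with the monotonicity of $V$, shows that $s\le Y/c$. By the first assertion and convexity, an affine image of $\Gamma$ lies between the two sets $\{|x|^2/2\pm\eta\le y\le1\}$, where $\eta=c(s/Y+1/m)^\alpha$. Thus $d(\Gamma,\Sigma)\le1+c\eta$, and the second assertion bounds $s/Y$ as required.
\end{proof}

\begin{proof}[Proof of Theorem 1]
It suffices to consider large $m$. Since $\psi$ grows at least linearly, $\delta m^{(n+2)/2}\le c(f)\,Y(1+Y)^n$. Hence $Y\ge c'm^{(n+2)/(2n+2)}$. Apply Proposition \ref{final} with $s=\log m$ and $\beta$ close to $1$. Put $A_mx=A(x/\sqrt s)$ and $u=\psi_m\circ A_m-\min\psi_m$. For $|x|\le2\sqrt s$,
$$
\big|u(x)-|x|^2/2\big|\le c\,s\Big(\frac sY+\frac1m\Big)^{\beta/2}\le c\,m^{-\alpha},
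$$
and so $|e^{-u}-e^{-|x|^2/2}|\le c\,m^{-\alpha}e^{-|x|^2/2}$ there. For $|x|\ge2\sqrt s$, convexity gives $u(x)\ge\sqrt s\,|x|/2$. On that region both $e^{-u}$ and $e^{-|x|^2/2}$ have supremum and integral at most $c\,s^{n/2}e^{-s}\le c\,m^{-\alpha}$. This proves the estimate for $p=1$ and $p=\infty$, and the remaining $p$ follow by interpolation.
\end{proof}

\begin{thebibliography}{99}
\small

\bibitem{ANRSY} M. A. Alfonseca, F. Nazarov, D. Ryabogin, A. Stancu and V. Yaskin, {\em Two results on the homothety conjecture for convex bodies of flotation on the plane}, preprint.

\bibitem{An1} B. Andrews, {\em Contraction of convex hypersurfaces by their affine normal}, J. Differential Geom. 43 (1996), 207--230.

\bibitem{An2} B. Andrews, {\em Evolving convex curves}, Calc. Var. Partial Differential Equations 7 (1998), 315--371.

\bibitem{An3} B. Andrews, {\em Motion of hypersurfaces by Gauss curvature}, Pacific J. Math. 195 (2000), 1--34.

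\bibitem{AL} M. Avellaneda and F.-H. Lin, {\em Compactness methods in the theory of homogenization}, Comm. Pure Appl. Math. 40 (1987), 803--847.

\bibitem{BL} I. B\'ar\'any and D. G. Larman, {\em Convex bodies, economic cap coverings, random polytopes}, Mathematika 35 (1988), 274--291.

\bibitem{BCMR} P. Blanc, F. Charro, J. J. Manfredi and J. D. Rossi, {\em A nonlinear mean value property for Monge--Amp\`ere}, arXiv:2006.10024.

\bibitem{KK} D.-S. Kim and Y. H. Kim, {\em Some characterizations of spheres and elliptic paraboloids II}, Linear Algebra Appl. 438 (2013), 1356--1364.

\bibitem{LSW} B. Li, C. Sch\"utt and E. M. Werner, {\em Floating functions}, Israel J. Math. 231 (2019), 181--210; arXiv:1711.11088.

\bibitem{LT} J. Loftin and M.-P. Tsui, {\em Ancient solutions of the affine normal flow}, J. Differential Geom. 78 (2008), 113--162.

\bibitem{Mo} L. Moisan, {\em Affine plane curve evolution: a fully consistent scheme}, IEEE Trans. Image Process. 7 (1998), 411--420.

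\bibitem{Sa} O. Savin, {\em Small perturbation solutions for elliptic equations}, Comm. Partial Differential Equations 32 (2007), 557--578.

\bibitem{Sch} R. Schneider, {\em Convex Bodies: The Brunn--Minkowski Theory}, 2nd ed., Cambridge University Press, 2014.

\bibitem{SW1} C. Sch\"utt and E. Werner, {\em The convex floating body}, Math. Scand. 66 (1990), 275--290.

\bibitem{SW2} C. Sch\"utt and E. Werner, {\em Homothetic floating bodies}, Geom. Dedicata 49 (1994), 335--348.

\bibitem{St} A. Stancu, {\em The floating body problem}, Bull. London Math. Soc. 38 (2006), 839--846.

\bibitem{Sz} G. Szeg\H o, {\em Orthogonal Polynomials}, 4th ed., American Mathematical Society, 1975.

\bibitem{WY} E. M. Werner and D. Ye, {\em On the homothety conjecture}, Indiana Univ. Math. J. 60 (2011), 1--20.

\bibitem{Rev} {\em The homothety conjecture for centrally symmetric planar convex bodies and bodies of revolution}, arXiv:2612.31613 (2026).

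\end{thebibliography}

\end{document}
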